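# Generic blow-up for the focusing wave equation in dimension at most three is of ODE type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\partial_t^2u-\Delta u=|u|^{p-1}u$ on $\mathbb R^{1+N}$, for $N\le3$ and every $p>1$. We prove that, among all $C^2\times C^1$ data that vanish at infinity and blow up, those whose first singularities are stable and of ODE type form an open dense set. The remaining blow-up data have measure zero for every nondegenerate Gaussian measure. No symmetry, sign or size condition is imposed. This proves the generic blow-up conjecture of Bizoń, Chmaj and Tabor, including the energy-critical and supercritical cases, and answers a question of Krieger and Nahas.

## 1. Introduction

We study real solutions of
$$\partial_t^2u-\Delta u=f(u):=|u|^{p-1}u,\qquad (u,\partial_tu)|_{t=0}=\Phi=(\varphi_0,\varphi_1),\qquad x\in\mathbb R^N.\tag{1}$$
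Put $a=\frac2{p-1}$ and $\kappa_0=(a(a+1))^{1/(p-1)}$. Then $\pm\kappa_0(T-t)^{-a}$ solves (1).

In radial simulations with $N=3$ and $p=3,5,7$, Bizoń, Chmaj and Tabor [BCT] found that this ODE solution gives the leading asymptotics of blow-up for generic large data. This has since been stated as a conjecture; see [D1, KN]. The word "generic" is needed, because there are nonconstant self-similar profiles [BMW] and type II blow-up solutions [KST].

### 1.1. Previous results

- **Classification.** For $N=1$, Merle and Zaag classified all blow-up behaviours; see [MZ07, MZ12] and the survey [Z]. Their theory extends to radial solutions away from the origin when $p\le 1+\frac4{N-1}$ [MZ11]. Our contribution concerns $N=2,3$.
- **Rates.** For $p\le1+\frac4{N-1}$, the blow-up rate at non-characteristic points is the ODE rate in averaged norms [MZ03, MZ05]. This does not identify the profile. For larger Sobolev subcritical $p$, the known general bounds are not believed to be sharp [Z].
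- **Stability.** ODE blow-up is stable under small perturbations. See Donninger and Schörkhuber [DS], Merle and Zaag [MZ15], Donninger [D2] and, for all $N$ and $p$, Ostermann [O] and Kadar and Li [KL]. These theorems start near a solution already known to have ODE blow-up.
- **Special data.** For $N\le3$, Caffarelli and Friedman [CF] obtained a $C^1$ spacelike blow-up surface under positivity and monotonicity conditions on the data.
- **Instability.** For $N=3$ and $p=5$, Krieger and Nahas [KN] proved that the type II solutions of [KST] with small radiation lie in the closure of an open set of blow-up data. They left open whether every open subset of that set contains data leading to type I blow-up, that is, blow-up of the energy norm.

To our knowledge, density of ODE blow-up was not known for any $p$ when $N\ge2$.

### 1.2. Results

Let $\mathcal D=C^2(\mathbb R^N)\times C^1(\mathbb R^N)$, with the topology of $C^2\times C^1$ convergence on compact sets. For $N\le3$, each $\Phi\in\mathcal D$ has a maximal solution, of class $C^1$, on a domain
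$$D=\{(t,x):0\le t<\tau(x)\}.$$
Either $\tau=\tau_\Phi\equiv\infty$, or $\tau$ is positive and $1$-Lipschitz.

**Definition.** We call $x_0$ an *ODE point* of $\Phi$ if $\tau$ is finite and $C^1$ near $x_0$, $|\nabla\tau(x_0)|<1$, and
$$\lim_{D\ni(t,x)\to(\tau(x_0),x_0)}(\tau(x)-t)^a\,u(t,x)=\pm\kappa_0\big(1-|\nabla\tau(x_0)|^2\big)^{\frac1{p-1}}.\tag2$$
It is a *stable ODE point* if $(\Phi,x_0)$ has a neighbourhood in $\mathcal D\times\mathbb R^N$ on which $(\tilde\Phi,x)\mapsto\tau_{\tilde\Phi}(x)$ is continuous and $x$ is an ODE point of $\tilde\Phi$.

Let $\mathcal X=C_0^2\times C_0^1$ be the Banach space of data that vanish at infinity together with these derivatives. Put $T=\inf\tau$ and
$$\mathcal B=\{\Phi\in\mathcal X:T<\infty\}.$$
For $\Phi\in\mathcal B$ the infimum is attained, and we call the minimisers *first blow-up points*. Let $\mathcal O$ be the set of $\Phi\in\mathcal B$ all of whose first blow-up points are stable ODE points.

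A topological vector space $\mathcal Y$ is *admissible* if it embeds continuously in $\mathcal X$ and contains all pairs of radial test functions. Examples are $\mathcal X$, $H^k\times H^{k-1}$ for $k\ge4$, $C_c^\infty\times C_c^\infty$, and their radial subspaces.

**Theorem 1.** *Let $N\le3$ and $p>1$, and let $\mathcal Y$ be admissible.*

*(a) The set $\mathcal O\cap\mathcal Y$ is open in $\mathcal Y$ and dense in $\mathcal B\cap\mathcal Y$.*

*(b) For every $\Phi\in\mathcal X$ and every $h\in C_0^1$ with $h>0$, the set of $\lambda\in\mathbb R$ with $(\varphi_0,\varphi_1+\lambda h)\in\mathcal B\setminus\mathcal O$ has Lebesgue measure zero.*

*(c) If $\mathcal Y$ is a separable Banach space, then $(\mathcal B\setminus\mathcal O)\cap\mathcal Y$ is null for every Gaussian measure with full support in $\mathcal Y$.*

*(d) If $\Phi\in\mathcal O$ and $x_0$ is a first blow-up point, then as $t\uparrow T$,*
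$$(T-t)^a\|u(t)\|_{L^\infty}\to\kappa_0,\qquad (T-t)^au\big(t,x_0+(T-t)y\big)\to\pm\kappa_0,$$
*locally uniformly in $y\in\mathbb R^N$.*

**Corollary 2.** *Let $N=3$ and $p=5$. Every nonempty open set of finite-time blow-up data in $\dot H^1\times L^2$, or in its radial subspace, contains smooth compactly supported data in $\mathcal O$. For these data $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\uparrow T$.*

This answers the question of [KN].

The method also applies after the first blow-up time, and needs no decay. Write
$$J(t,x)=\{(t',x'):0\le t'\le t-|x-x'|\}.$$
A *tip* is a point $P\notin D$ with $J(P)\setminus\{P\}\subset D$: a singular point with no other singular point in its past. A point $x_0$ is *non-characteristic* if $\tau(x_0)<\infty$ and $\tau(x)\ge\tau(x_0)-\theta|x-x_0|$ for some $\theta<1$ and all $x$.

**Theorem 3.** *Let $N\le3$, $p>1$, $\Phi\in\mathcal D$, and $h\in C^1$ with $h>0$. For almost every $\lambda$, the solution with data $(\varphi_0,\varphi_1+\lambda h)$ is global or has the following properties.*

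*(a) Every local minimum point of $\tau$ is a stable ODE point.*

*(b) If $(\tau(x_0),x_0)$ is a tip, then $x_0$ is a limit of stable ODE points.*

*(c) Almost every non-characteristic point is a stable ODE point.*

We do not treat $N\ge4$, nor the next-order spatial pattern of blow-up that is also described in [BCT].

### 1.3. The method

Our argument has a parallel in Merle and Zaag's proof that characteristic points are isolated when $N=1$ [MZ12]. They view a singularity from a neighbouring vertex. Moving the vertex excites a mode that grows like $e^s$ in similarity variables. As the solution must exist in the neighbouring cone, only one soliton survives, and a trapping theorem finishes the proof.

We work with neighbouring data as well as neighbouring points.

1. A positive change of the data dominates every displacement of the vertex: $|\nabla_{t,x}u|\le C\partial_\lambda u$.
2. For almost every $\lambda$, the neighbouring solutions exist in cones whose vertices move at most linearly with $\lambda$. Hence no linearised perturbation grows faster than the vertex mode.
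3. This forces a single soliton, which is then trapped.

The Lyapunov functional and the classification of stationary solutions used in [MZ12] are not available in our generality. We replace them by positivity of the wave propagator, whose use goes back to Keller [Ke].

Cones of monotonicity are used as in [CF]. Section 4 is modelled on the boundary Harnack approach to free boundaries of Athanasopoulos and Caffarelli [AC]. Monotone families are a standard route to genericity in elliptic and parabolic problems; see [MM, FRS, CCMS]. The proofs rely on none of these results.

## 2. Preliminaries

In Sections 2–6 we take $N=3$. Solutions in lower dimensions are regarded as independent of the remaining variables.

We write $\mathbf e=(1,0,0,0)$ and $\partial=(\partial_t,\nabla)$. Norms and scalar products on $\mathbb R^4$ are Euclidean. A set $K\subset\{t\ge0\}$ is a *past set* if $J(X)\subset K$ for all $X\in K$.

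Let $\langle\cdot\rangle$ be the mean over $\omega\in S^2$. The Duhamel operator is
$$GF(t,x)=\int_0^t r\,\langle F(t-r,x+r\omega)\rangle\,dr .$$
It is convolution with the positive measure $E=\delta(t-|x|)/(4\pi|x|)$. The classical identity $(\partial_t^2-\Delta)1_{\{t>|x|\}}=8\pi E$ gives $E*E=\frac1{8\pi}1_{\{t>|x|\}}$. Thus, for bounded Borel $F$,
$$GGF(X)=\frac1{8\pi}\int_{J(X)}F.\tag3$$

By Kirchhoff's formula, the free wave $g$ with data $\Phi\in\mathcal D$ is $C^1$. A solution of (1) is a continuous solution of $u=g+Gf(u)$. The domain $D$ is the union of all relatively open past sets on which a solution exists. Put $V=f'(u)\ge0$. Picard iteration and Gronwall's lemma give the following standard facts.

- We have $u\in C^1(D)$ and $\partial_\mu u=g_\mu+G(V\partial_\mu u)$. Here $g_j=\partial_jg$ for $j=1,2,3$, and $g_0=\partial_tg+t\langle f(\varphi_0(x+t\omega))\rangle$.
- The set $\{(X,\Phi):X\in D_\Phi\}$ is open, so $\tau_\Phi(x)$ is lower semicontinuous in $(\Phi,x)$. On this set, $u$, $\partial u$ and the function $\psi$ defined below are jointly continuous.
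- For data $\Phi+\lambda\mathbf h$, the solution is $C^1$ in $(X,\lambda)$ and $\partial_\lambda u=H+G(V\partial_\lambda u)$, where $H$ is the free wave with data $\mathbf h$.

**Lemma 4 (comparison).** *Let $w$ and $U\ge0$ be continuous on $J(X)\cap\{t\ge t_0\}$. If $w\ge G(1_{\{t\ge t_0\}}Uw)$ there, then $w\ge0$ there.*

*Proof.* The negative part satisfies $w_-\le G(1_{\{t\ge t_0\}}Uw_-)$. Apply Gronwall's lemma to its supremum on time slices. ∎

Define $\psi$ on $D$ by
$$\psi=1+G(V\psi).$$
By comparison, $\psi\ge1$. For every compact past set $K$,
$$|\partial u|\le C\psi\quad\text{on }K\cap D,\tag4$$
where $C$ depends only on $\max_\mu\sup_K|g_\mu|$. To see this, apply Lemma 4 to $C\psi\pm\partial_\mu u$.

If $Q\notin D$, any point of least time in the compact set $J(Q)\setminus D$ is a tip. Given a tip $P=(t_P,x_P)$, we write
$$d=t_P-t,\qquad \mathcal C_s=J(P)\cap\{0<d\le s\},\qquad G_sF=G(1_{\{d\le s\}}F).$$
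Each of $w=u,\psi,\partial_\mu u$ solves an equation $w=g_w+GF_w$. We define its *past part* by
$$w^{[s]}=g_w+G(1_{\{d>s\}}F_w),\qquad\text{so that}\qquad w=w^{[s]}+G_sF_w,$$
and extend this notation linearly.

Fix $0<s\le t_P$. For small $\eta>0$, the compact set $J(P+\eta\mathbf e)\cap\{d\ge s\}$ lies in $D$. Hence $w^{[s]}$ is defined and continuous on all of $J(P+\eta\mathbf e)\cap\{d\le s\}$, including points outside $D$. In the uniform norm on that set, it depends continuously on the data.

If $q>0$ and $|F|\le d^{-q-2}$ on $J(P)\setminus\{P\}$, then
$$|G(1_{\{d>s\}}F)|\le\int_s^\infty\rho^{-q-1}d\rho=s^{-q}/q\quad\text{on }\mathcal C_s.\tag5$$
We often use $a(p-1)=2$.

**Lemma 5 (nondegeneracy).** *There is $\varepsilon_0=\varepsilon_0(p)>0$ such that, at every tip,*
$$\sup_{\mathcal C_s}|u^{[s]}|\ge\varepsilon_0s^{-a}\qquad(0<s\le t_P).$$
*In particular, $u$ is unbounded on $J(P)\setminus\{P\}$.*

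*Proof.* Choose $\varepsilon_0$ with $2p(2\varepsilon_0)^{p-1}\le\frac12$. If the inequality fails, then by continuity $|u^{[s]}|\le\varepsilon_0s^{-a}$ on $J(P+\eta\mathbf e)\cap\{d\le s\}$ for some $0<\eta\le s$.

On this set $G_s$ has norm at most $2s^2$. So $w\mapsto u^{[s]}+G_sf(w)$ is a contraction of the ball of continuous functions with $|w|\le2\varepsilon_0s^{-a}$. Its fixed point extends $u$ to $J(P+\eta\mathbf e)$, contradicting $P\notin D$.

If $u$ were bounded on $J(P)\setminus\{P\}$, then $u^{[s]}$ would be bounded uniformly in $s$. ∎

**Lemma 6 (doubling).** *Let $A\ge1$, $X=(t_X,x_X)$, $0<\delta\le\min(1,t_X)$, and $\Gamma=J(X)\cap\{t\ge t_X-\delta\}$. Let $(Y,\sigma)\mapsto u_\sigma(Y)$ be $C^1$ on $\Gamma\times[0,\delta]$, with*
$$|\partial u_\sigma|\le A\,\partial_\sigma u_\sigma,\qquad u_\sigma(X)\ge-A+G(1_\Gamma|u_\sigma|^p)(X).$$
*Then $u_0(X)\le C(A,p)\,\delta^{-a}$.*

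*Proof.* Suppose $u_\sigma(X)\ge M\ge A$. Put $r=3M^{-1/a}$ and $\sigma'=\sigma+2Ar$, and suppose $\sigma'\le\delta$.

Every $Y\in J(X)\cap\{t\ge t_X-r\}$ satisfies $|Y-X|\le2r$. So the function is nondecreasing along the segment from $(X,\sigma)$ to $(Y,\sigma')$, and $u_{\sigma'}(Y)\ge M$. Hence
$$u_{\sigma'}(X)\ge-A+\tfrac12r^2M^p=-A+\tfrac92M\ge2M.$$

If $M=u_0(X)\ge A$, repeat this with $M,2M,4M,\dots$. The increments of $\sigma$ sum to $6AM^{-1/a}/(1-2^{-1/a})$. This sum must exceed $\delta$, since $u_\delta(X)$ is finite. If $u_0(X)<A$, the bound follows from $\delta\le1$. ∎

## 3. Two-sided bounds from a neighbouring family

**Definition.** A tip $P$ is *regular* if there are $B,r>0$ such that, after replacing $u$ by $-u$ if necessary,
$$B^{-1}d^{-a}\le u\le Bd^{-a},\qquad B^{-1}d^{-a-1}\le\psi\le Bd^{-a-1}\qquad\text{on }\mathcal C_r.\tag6$$
The rate $d^{-a-1}$ is the one produced by displacing the vertex.

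**Proposition 7.** *Let $P$ be a tip, $A\ge1$, $0<r_0\le\min(1,t_P)$, and*
$$\Omega=\{(X,\sigma):X\in\mathcal C_{r_0},\ 0\le\sigma\le d(X)/A\}.$$
*Let $u_\sigma(X)$ be $C^1$ and $\psi_\sigma(X)$ be continuous on $\Omega$, with $u_0=u$ and $\psi_0=\psi$. Assume:*

*(H1) $t_P\le A$, $|g|\le A$ on $J(P)$, and $|u|+\psi\le A$ on $J(P)\cap\{d\ge r_0/2\}$;*

*(H2) $u_\sigma\ge-A+G_{r_0}|u_\sigma|^p$ and $\psi_\sigma\ge1+G_{r_0}(f'(u_\sigma)\psi_\sigma)$ on $\Omega$;*

*(H3) $|\partial u_\sigma|\le A\psi_\sigma$ and $\psi_\sigma\le A\,\partial_\sigma u_\sigma$ on $\Omega$.*

*Then (6) holds, with $B$ and $r$ depending only on $p$, $A$ and $r_0$.*

*Proof.* All constants depend only on $p,A,r_0$.

**Step 1: upper bound for $u$.** Let $X\in\mathcal C_{r_0/2}$ and $\delta=d(X)/(2A)$. Apply Lemma 6, with constant $A^2$, to the family $u_{\delta+\sigma}$. Since $\partial_\sigma u_\sigma\ge0$, we get
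$$-A\le u(X)\le u_{d(X)/(2A)}(X)\le Cd(X)^{-a}.\tag7$$
With (H1), this gives $|u|\le Cd^{-a}$ on $J(P)\setminus\{P\}$. By (5),
$$|u^{[s]}|\le Cs^{-a}\quad\text{on }\mathcal C_s,\qquad 0<s\le r_0.\tag8$$

**Step 2: mass at every scale.** We claim that, for some $L>1$ and all $s\le r_0/L$,
$$\int_S|u|^p\ge cs^{2-a},\qquad S=J(P)\cap\{s<d\le Ls\}.\tag9$$
By Lemma 5 there is $X\in\mathcal C_s$ with $|u^{[s]}(X)|\ge\frac12\varepsilon_0s^{-a}$. By (8) we can fix $L_1>1$ such that $|u^{[L_1s]}(X)|\le\frac14\varepsilon_0s^{-a}$. With $\chi=1_{\{s<d\le L_1s\}}$, it follows that
$$\tfrac14\varepsilon_0s^{-a}\le G(\chi|u|^p)(X)\le Cs^{-2}G(\chi|u|)(X).$$
For $L\ge L_1$, (8) gives $|u|\le C(Ls)^{-a}+G(1_S|u|^p)$ on $S$. Inserting this and using (3), we obtain
$$cs^{2-a}\le CL_1^2L^{-a}s^{2-a}+\frac1{8\pi}\int_S|u|^p.$$
Taking $L$ large proves (9).

**Step 3: lower bound for $u$.** Let $0<\eta<\frac12$, and let $X\in J(P)$ satisfy $d(X)=\eta s$. The cone $J(X)$ contains every $Y=(t',y)\in S$ with $|y-x_P|\le d(Y)-2\eta s$. So $S\setminus J(X)$ has volume at most $C\eta s^4$. Since $|u|^p\le Cs^{-a-2}$ on $S$, we can fix $\eta$ so small that
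$$\int_{S\cap J(X)}|u|^p\ge cs^{2-a}.$$

Put $\rho=Ls$. By (H2), $u\ge-A+G_\rho|u|^p$ on $\mathcal C_\rho$. Apply $G_\rho$ and use (3). For small $s$,
$$G_\rho|u|(X)\ge-\tfrac12A\rho^2+\frac1{8\pi}\int_{S\cap J(X)}|u|^p\ge cs^{2-a}.$$
The measure defining $G_\rho(\cdot)(X)$ has mass at most $\rho^2/2$. Hölder's inequality gives
$$G_\rho|u|^p(X)\ge(\rho^2/2)^{1-p}(cs^{2-a})^p=c's^{-a}.$$
Thus $u(X)\ge-A+c's^{-a}$. Hence $u\ge cd^{-a}$ on $\mathcal C_{r_1}$, for some $r_1\le r_0/2$.

**Step 4: upper bound for $\psi$.** On $J(P)\cap\{d\ge r_1\}$ we have $V\le C$, and so $\psi\le C$ by Gronwall's lemma. Hence $\psi\le C_1+G_{r_1}(V\psi)$ on $\mathcal C_{r_1}$.

Let $(X,\sigma)\in\Omega$ with $X\in\mathcal C_{r_1}$. On $J(X)\cap\mathcal C_{r_1}$ we have $u_\sigma\ge u>0$, so $f'(u_\sigma)\ge V$. By (H2), $\psi_\sigma\ge1+G_{r_1}(V\psi_\sigma)$ there. Comparison and (H3) give
$$\psi(X)\le C_1\psi_\sigma(X)\le C_1A\,\partial_\sigma u_\sigma(X).$$
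Integrate over $0\le\sigma\le d(X)/(2A)$ and use (7). This gives $\psi\le Cd^{-a-1}$ on $\mathcal C_{r_1}$.

**Step 5: lower bound for $\psi$.** Let $X=(t,x)\in\mathcal C_{r_1/2}$, $d=d(X)$, and $F_\omega(r)=f(u(t-r,x+r\omega))$. By (H3), $|F_\omega'|\le\sqrt2AV\psi$ along this ray for $r\le r_1-d$. Therefore
$$\psi(X)\ge c\Big\langle\int_d^{r_1-d}r|F_\omega'(r)|\,dr\Big\rangle\ge cd\,\big\langle F_\omega(d)-F_\omega(r_1-d)\big\rangle\ge cd\,(c\,d^{-a-2}-C).$$
For small $d$ this is at least $cd^{-a-1}$. ∎

## 4. A ratio limit theorem

At a regular tip, all first derivatives of $u$ become proportional to $\psi$.

**Proposition 8.** *Let $P$ be a tip at which (6) holds. There is $n=(n_0,n')\in\mathbb R^4$ with $n_0>|n'|$ such that, as $s\to0$,*
$$\sup_{\mathcal C_s}\left|\frac{(\partial u)^{[s]}}{\psi^{[s]}}-n\right|\to0,\qquad\inf_{\mathcal C_s}u^{[s]}\to\infty.$$

*Proof.* Fix $v=\partial_\mu u$. For $s\le r$, let $m(s)$ and $M(s)$ be the infimum and supremum of $v^{[s]}/\psi^{[s]}$ on $\mathcal C_s$. They are finite, because $v^{[s]}$ is bounded and $\psi^{[s]}\ge1$.

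Let $w$ be either $v-m(s)\psi$ or $M(s)\psi-v$. On $\mathcal C_s$ we have $w^{[s]}\ge0$ and $w=w^{[s]}+G_s(Vw)$. By comparison, $w\ge0$ there. For $s'<s$,
$$w^{[s']}=w^{[s]}+G(1_{\{s'<d\le s\}}Vw)\ge0\quad\text{on }\mathcal C_{s'}.\tag{10}$$
So the intervals $[m(s),M(s)]$ are nested. We show that they shrink geometrically.

Let $\Sigma=\{s/2\le d\le s,\ |x-x_P|\le s/8\}$ and $\operatorname{osc}(s)=M(s)-m(s)$. The two choices of $w$ add up to $\operatorname{osc}(s)\psi$. By (6), one of them satisfies
$$\int_\Sigma Vw\ge\tfrac12\operatorname{osc}(s)\int_\Sigma V\psi\ge c\operatorname{osc}(s)\,s^{1-a}.$$
Fix this $w$ and put $F=1_\Sigma Vw$. Then $w\ge GF$ on $\mathcal C_s$.

On $J(P)$, the function $GF$ vanishes outside $\{s/8<d\le s\}$. Indeed, suppose a point $Z\in\Sigma$ lies on the backward light cone of $Y\in J(P)$. Then $d(Y)\le s$ and
$$s/2-d(Y)\le d(Z)-d(Y)=|x_Z-x_Y|\le s/8+d(Y),$$
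so $d(Y)\ge3s/16$.

For $X\in\mathcal C_{s/8}$ we have $\Sigma\subset J(X)$. Using (10), the bound $V\ge cs^{-2}$ on $\mathcal C_s$, and (3), we get
$$w^{[s/8]}(X)\ge cs^{-2}GGF(X)=\frac{cs^{-2}}{8\pi}\int_\Sigma Vw\ge c\operatorname{osc}(s)\,s^{-a-1}.$$
By (5) and (6), $\psi^{[s/8]}\le Cs^{-a-1}$ on $\mathcal C_{s/8}$. Hence $w^{[s/8]}\ge c\operatorname{osc}(s)\psi^{[s/8]}$ there. This gives
$$\operatorname{osc}(s/8)\le(1-c)\operatorname{osc}(s),$$
with $c>0$ independent of $s$. The intervals therefore shrink to a point $n_\mu$, which proves the first limit.

We also showed that $m(s)\le v/\psi\le M(s)$ on $\mathcal C_s$. Thus $\partial u=(n+o(1))\psi$ in the cone as $d\to0$.

Let $e=(1,\omega)$ with $|\omega|=1$. If $n\cdot e\le0$, then $e\cdot\partial u(P-\rho e)\le o(\rho^{-a-1})$. Integrating in $\rho$ gives $u(P-\rho e)\le o(\rho^{-a})$, which contradicts (6). So $n\cdot e>0$ for every $\omega$, that is, $n_0>|n'|$.

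Finally, on $\mathcal C_s$,
$$u^{[s]}=u^{[r]}+G(1_{\{s<d\le r\}}u^p)\ge-C+c\int_s^r(\rho-s)\rho^{-a-2}d\rho,$$
and the right side tends to infinity. ∎

## 5. Trapping

**Proposition 9.** *If $P$ is a regular tip, then $x_P$ is a stable ODE point.*

*Proof.* We may assume (6). Take $n$ from Proposition 8, put $\beta=-n'/n_0$, and fix $\theta$ with $|\beta|<\theta<1$. Tildes refer to data $\tilde\Phi$ near $\Phi$, and the case $\tilde\Phi=\Phi$ is included.

**Step 1: the trap.** Given $\varepsilon>0$, choose $s\le\min(1,r)$ such that
$$u^{[s]}\ge1,\qquad|(\partial u)^{[s]}-n\psi^{[s]}|\le\tfrac\varepsilon2\psi^{[s]}\qquad\text{on }\mathcal C_s.$$
Put $W=J(P+\eta\mathbf e)\cap\{t\ge t_P-s\}$. The past parts are continuous in the point and in the data. So we can choose $\eta>0$ and a neighbourhood $\mathcal U$ of $\Phi$ such that, for all $\tilde\Phi\in\mathcal U$:

- $J(P+\eta\mathbf e)\cap\{t\le t_P-s\}\subset\tilde D$;
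- $\tilde u^{[s]}>0$ and $|(\partial\tilde u)^{[s]}-n\tilde\psi^{[s]}|\le\varepsilon\tilde\psi^{[s]}$ on $W$.

Apply comparison to $\tilde u$, with potential $|\tilde u|^{p-1}$. Apply it also to $\varepsilon\tilde\psi-e\cdot(\partial\tilde u-n\tilde\psi)$ for each unit vector $e$. We obtain
$$\tilde u>0,\qquad\tilde u\ge G_s\tilde u^p,\qquad|\partial\tilde u-n\tilde\psi|\le\varepsilon\tilde\psi\qquad\text{on }W\cap\tilde D.\tag{11}$$
We take $\varepsilon$ so small that this implies
$$\partial_t\tilde u\ge\tfrac12n_0\tilde\psi,\qquad|\nabla\tilde u|\le\theta\,\partial_t\tilde u,\qquad\left|\frac{\nabla\tilde u}{\partial_t\tilde u}+\beta\right|\le C\varepsilon\qquad\text{on }W\cap\tilde D,\tag{12}$$
where $C$ depends only on $n$.

**Step 2: continuity of the blow-up time.** Fix $0<\delta\le\min(s,\eta)$ and suppose $P+\delta\mathbf e\in\tilde D$. By (11) and (12), Lemma 6 applies at $P$ to the family $\tilde u(\cdot+\sigma\mathbf e)$, with $A=2$. So for $0<\rho<s$,
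$$\tilde u(P-\rho\mathbf e)\le\tilde u(P)\le C(2,p)\delta^{-a}.$$
By (6) we can fix $\rho$ with $u(P-\rho\mathbf e)>C(2,p)\delta^{-a}$. This is a contradiction when $\tilde\Phi$ is close enough to $\Phi$.

Together with lower semicontinuity and the $1$-Lipschitz bound, this shows that $(\tilde\Phi,x)\mapsto\tilde\tau(x)$ is continuous at $(\Phi,x_P)$.

Put $b=\frac14\min(s,\eta)$, and shrink $\mathcal U$ so that $|\tilde\tau(x_P)-t_P|<b$. For $|y-x_P|\le b$, the point $Q=(\tilde\tau(y),y)$ then lies in $W$, and $t_Q>t_P-s/2$.

**Step 3: each such $Q$ is a tip.** The interior of $J(Q)$ is convex and lies in $\tilde D$. By (12), $\tilde u$ is nondecreasing in $W\cap\tilde D$ along every vector $(e_0,e')$ with $e_0\ge\theta|e'|$. Hence
$$0<\tilde u(Y)\le\tilde u\big(Q-(1-\theta)(t_Q-t_Y)\mathbf e\big)\qquad\text{for }Y\in J(Q)\cap W\cap\tilde D.\tag{13}$$
This holds first for $Y$ in the interior of $J(Q)$, and then in general by continuity.

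The cone $J(Q)$ contains a tip $Q'$. If $Q'\ne Q$, then (13) shows that $\tilde u$ is bounded on $J(Q')\setminus\{Q'\}$, contradicting Lemma 5. So $Q$ is a tip. Lemma 5 and (13) now show that $\tilde u(t,y)\uparrow\infty$ as $t\uparrow\tilde\tau(y)$.

**Step 4: the slope of the surface.** For large $M$ and $|y-x_P|\le b$, there is a unique $\tau_M(y)\in(t_P-s,\tilde\tau(y))$ with $\tilde u(\tau_M(y),y)=M$. By the implicit function theorem, $\nabla\tau_M=-\nabla\tilde u/\partial_t\tilde u$. Also $\tau_M\uparrow\tilde\tau$ as $M\to\infty$. So (12) gives
$$\tilde\tau\text{ is }\theta\text{-Lipschitz and }\tilde\tau(y)-\beta\cdot y\text{ is }C\varepsilon\text{-Lipschitz on }\{|y-x_P|\le b\}.\tag{14}$$

**Step 5: nearby tips are regular.** Let $|y-x_P|\le b/2$. We apply Proposition 7 to $\tilde u$ at $Q$, with $r_0=b/2$ and with the family obtained by moving the vertex:
$$u_\sigma=\tilde u(\cdot+\sigma\mathbf e),\qquad\psi_\sigma=\tilde\psi(\cdot+\sigma\mathbf e).$$
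For $(t,x)\in J(Q)$ with $0<t_Q-t\le r_0$, (14) gives $\tilde\tau(x)-t\ge(1-\theta)(t_Q-t)$. So if $A>1/(1-\theta)$, all the translated points lie in $W\cap\tilde D$.

Hypothesis (H2) follows from (11) and the equation for $\tilde\psi$, by discarding part of a nonnegative integral. For large $A$, (H3) follows from (11) and (12), and (H1) holds because $Q$ is a tip. Thus $Q$ is regular.

For fixed $\tilde\Phi$, the union over these $y$ of the sets $J(Q)\cap\{t\le t_Q-r_0/2\}$ is a compact subset of $\tilde D$. So $A$, and hence the constants in (6), can be chosen independently of $y$.

**Step 6: $\tau$ is $C^1$.** Take $\tilde\Phi=\Phi$. Since $\varepsilon$ was arbitrarily small, (14) shows that $\tau$ is differentiable at $x_P$, with $\nabla\tau(x_P)=\beta$. By Step 5, the same argument shows that $\tau$ is differentiable near $x_P$. Then (14) shows that $\nabla\tau$ is continuous at $x_P$. This too applies at all nearby points, so $\tau$ is $C^1$ near $x_P$.

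**Step 7: the profile.** Let $(t_j,x_j)\to P$ in $D$. Put $Q_j=(\tau(x_j),x_j)$, $\rho_j=\tau(x_j)-t_j$, and
$$U_j(Y)=\rho_j^a\,u(Q_j+\rho_jY).$$
By Step 5 and (4), on each compact subset of the cone $\{|x|<-t\}$ and for large $j$,
$$B^{-1}|t|^{-a}\le U_j\le B|t|^{-a},\qquad|\partial U_j|\le C|t|^{-a-1}.$$
So a subsequence converges locally uniformly to a distributional solution $U$ of $(\partial_t^2-\Delta)U=U^p$ in that cone.

Since $\varepsilon$ in (11) is arbitrary, $\partial u/\psi\to n$ as we approach $P$ in $D$. With the uniform bounds (6), this gives $e\cdot\partial U=0$ whenever $e\cdot n=0$. The cone is convex, so $U=F(z)$ with $z=\beta\cdot x-t\in(0,\infty)$. Here
$$(1-|\beta|^2)F''=F^p,\qquad B^{-1}z^{-a}\le F\le Bz^{-a},\qquad|F'|\le Cz^{-a-1}.$$
Letting $z\to\infty$, we see that the first integral $\frac12(1-|\beta|^2)F'^2-\frac1{p+1}F^{p+1}$ vanishes. Since $F(0+)=\infty$, integration gives
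$$F(z)=\kappa_0(1-|\beta|^2)^{\frac1{p-1}}z^{-a}.$$
The limit does not depend on the subsequence. Evaluating at $Y=-\mathbf e$ proves (2).

We have shown that every regular tip gives an ODE point at which the blow-up time is jointly continuous. By Step 5, regularity is an open condition on $(\Phi,x_P)$. Hence $x_P$ is a stable ODE point. ∎

## 6. Almost every parameter is regular

Fix a cone $K=J(Z)$, a number $0\le\theta<1$, a point $x_*$, and
$$\ell(t,x)=t+\theta|x-x_*|.$$
Let $\Phi,\mathbf h\in\mathcal D$, and assume that the free wave $H$ with data $\mathbf h$ is positive on $K\cap\{t>0\}$. Write $u^\lambda,\psi^\lambda,D_\lambda$ for the objects associated with $\Phi+\lambda\mathbf h$.

**Proposition 10.** *For almost every $\lambda$, every minimiser of $\ell$ on $K\setminus D_\lambda$ is a regular tip of $u^\lambda$.*

*Proof.* It suffices to consider $\lambda$ in a bounded open interval $I$. Put
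$$\Theta(\lambda)=\min_{K\setminus D_\lambda}\ell,$$
with value $\infty$ if the set is empty. If $P$ is a minimiser, then
$$\ell(X)\le\Theta(\lambda)-(1-\theta)(t_P-t_X)\qquad\text{for }X\in J(P).\tag{15}$$
In particular, $P$ is a tip.

**Step 1: order.** Let $\lambda<\lambda'$. The difference $w=u^{\lambda'}-u^\lambda$ solves $w=(\lambda'-\lambda)H+G(Uw)$, where $U=\int_0^1f'(u^\lambda+\xi w)\,d\xi\ge0$. By comparison, $u^\lambda\le u^{\lambda'}$ on $K\cap D_\lambda\cap D_{\lambda'}$. It follows that
$$K\cap D_{\lambda_1}\cap D_{\lambda_2}\subset D_\lambda\qquad\text{for }\lambda_1<\lambda<\lambda_2.\tag{16}$$
Otherwise the past set on the left would contain a tip of $u^\lambda$. In its cone, $u^{\lambda_1}\le u^\lambda\le u^{\lambda_2}$ would be bounded, contradicting Lemma 5.

**Step 2: the parameter dominates translations.** Choose $t_0>0$ such that $K\cap\{t\le3t_0\}\subset D_\lambda$ for all $\lambda\in\bar I$. On this set $u^\lambda$ and $\psi^\lambda$ are uniformly bounded. Also $\partial_\lambda u^\lambda\ge0$ on $K\cap D_\lambda$, and $H\ge c>0$ on $K\cap\{t\ge t_0\}$. So on $K\cap D_\lambda\cap\{t\ge t_0\}$,
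$$\psi^\lambda\le C+G(1_{\{t\ge t_0\}}V\psi^\lambda),\qquad\partial_\lambda u^\lambda\ge c+G(1_{\{t\ge t_0\}}V\partial_\lambda u^\lambda).$$
Comparison and (4) give a constant $C_0$, independent of $\lambda\in I$, such that
$$|\partial u^\lambda|\le C_0\psi^\lambda,\qquad\psi^\lambda\le C_0\,\partial_\lambda u^\lambda\qquad\text{on }K\cap D_\lambda\cap\{t\ge t_0\}.\tag{17}$$

**Step 3: $\Theta$ rises and then falls.** We claim that, for $\lambda_1<\lambda<\lambda_2$ in $I$,
$$\Theta(\lambda)<\infty\quad\Longrightarrow\quad\Theta(\lambda)>\min\{\Theta(\lambda_1),\Theta(\lambda_2)\}.\tag{18}$$
Suppose not, and let $P$ be a minimiser for $\lambda$. By (15) and (16), $J(P)\setminus\{P\}\subset D_{\lambda'}$ for every $\lambda'\in[\lambda_1,\lambda_2]$.

Choose $0<\rho\le t_0$ with $\lambda\pm C_0^2\rho\in[\lambda_1,\lambda_2]$. Let $X\in J(P)\setminus\{P\}$ with $t_X\ge2t_0$. Integrate (17) along the paths $\sigma\mapsto(X-\sigma\mathbf e,\lambda\pm C_0^2\sigma)$, $0\le\sigma\le\rho$, and use Step 1. This gives
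$$u^{\lambda_1}(X-\rho\mathbf e)\le u^\lambda(X)\le u^{\lambda_2}(X-\rho\mathbf e).$$
The points $X-\rho\mathbf e$ stay in a compact subset of $J(P)\setminus\{P\}$. So $u^\lambda$ is bounded on $J(P)\setminus\{P\}$, contradicting Lemma 5. This proves (18).

Let $I_+$ be the set of $\lambda\in I$ such that $\Theta(\lambda_1)>\Theta(\lambda)$ for some $\lambda_1<\lambda$ in $I$. If $\lambda\in I_+$, then (18) gives $\Theta(\lambda_2)<\Theta(\lambda)$ for every $\lambda_2>\lambda$ in $I$. So $I_+$ is an interval on which $\Theta$ is finite and strictly decreasing.

Define $I_-$ in the same way with $\lambda_1>\lambda$. Every point outside $I_+\cup I_-$ maximises $\Theta$ on $I$. By (18), there is at most one such point at which $\Theta$ is finite.

The substitution $u^\lambda\mapsto-u^{-\lambda}$ replaces $\Phi$ by $-\Phi$, keeps $\mathbf h$, and exchanges the roles of $I_+$ and $I_-$. So it remains to treat $I_+$.

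**Step 4: points of differentiability.** By Lebesgue's theorem, $\Theta$ is differentiable at almost every interior point $\lambda$ of $I_+$. Fix such a $\lambda$ and any minimiser $P$. There are $L,\sigma_0>0$ with $\lambda+\sigma_0\in I$ and
$$\Theta(\lambda+\sigma)\ge\Theta(\lambda)-L\sigma\qquad(0\le\sigma\le\sigma_0).$$
Take $A>\max\{L/(1-\theta),\,t_P/\sigma_0\}$. By (15), every $X\in J(P)\setminus\{P\}$ lies in $D_{\lambda+\sigma}$ for $0\le\sigma\le d(X)/A$.

We apply Proposition 7 with $r_0=\min(1,t_0)$, $u_\sigma=u^{\lambda+\sigma}$ and $\psi_\sigma=\psi^{\lambda+\sigma}$, increasing $A$ as needed. Hypothesis (H1) holds because $P$ is a tip. Hypothesis (H3) is (17), since $t_P>3t_0$.

For (H2), choose $\lambda_1<\lambda$ with $\Theta(\lambda_1)>\Theta(\lambda)$. The whole compact cone $J(P)$ lies in $D_{\lambda_1}$. Hence $u_\sigma\ge u^{\lambda_1}\ge-C$ on $J(P)\cap D_{\lambda+\sigma}$, and so $f(u_\sigma)\ge|u_\sigma|^p-2C^p$ there. The integral equation now gives the first inequality of (H2). The second follows from the equation for $\psi^{\lambda+\sigma}$.

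Thus $P$ is regular. ∎

## 7. Proofs of the main results

### Proof of Theorem 3

It is enough to treat $N=3$. The free wave with data $(0,h)$ is $t\langle h(x+t\omega)\rangle$, which is positive for $t>0$. So Propositions 9 and 10 apply in every cone.

For (a) and (b), discard the null sets of parameters given by Proposition 10 for $\ell=t$ and all cones $J(Z)$ with rational vertex. Let $P$ be a tip. Choose rational $Z_j\to P$ with $P\in J(Z_j)$.

Since $J(P)\setminus D_\lambda=\{P\}$, the compact sets $J(Z_j)\setminus D_\lambda$ shrink to $P$. Their points of least time are regular tips. This proves (b).

If $x_P$ is a local minimum point of $\tau$, then $P=(\tau(x_P),x_P)$ is a tip by the $1$-Lipschitz bound. For large $j$, it is itself a point of least time in $J(Z_j)\setminus D_\lambda$. This proves (a).

For (c), fix a rational $\theta\in(0,1)$. Let $\mathcal N_\theta$ be the set of pairs $(\lambda,x_*)$ such that $\tau_\lambda(x_*)<\infty$, $x_*$ is not a stable ODE point, and
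$$\tau_\lambda(x)\ge\tau_\lambda(x_*)-\theta|x-x_*|\quad\text{for all }x.$$
This set is Borel: the function $\tau$ is lower semicontinuous, it suffices to test rational $x$, and stability is an open condition.

For such a pair, $(\tau_\lambda(x_*),x_*)$ minimises $t+\theta|x-x_*|$ on $J(m,x_*)\setminus D_\lambda$ for every large integer $m$. So for each fixed $x_*$, the corresponding set of $\lambda$ is null. Fubini's theorem, applied for each rational $\theta$, proves (c). ∎

### Proof of Theorem 1

We first localise. By continuous dependence at the zero datum and translation invariance, the following holds for all $\Phi\in\mathcal X$ and $T_1>0$. There are $R$ and a neighbourhood of $\Phi$ in $\mathcal X$ on which
$$\tilde\tau(x)>T_1\quad\text{and}\quad|\tilde u(t,x)|\le1\qquad\text{for }|x|\ge R,\ 0\le t\le T_1.\tag{19}$$
In particular, the first blow-up points of any $\Phi\in\mathcal B$ form a nonempty compact set.

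**Openness.** Let $\Phi_j\to\Phi\in\mathcal O$ in $\mathcal X$. Continuity of the blow-up time at a first blow-up point of $\Phi$ gives $\limsup T_j\le T$. So $\Phi_j\in\mathcal B$ for large $j$.

Suppose that, along a subsequence, $\Phi_j$ has a first blow-up point $x_j$ that is not a stable ODE point. By (19) we may assume $x_j\to x$. Lower semicontinuity gives $\tau(x)\le\liminf T_j\le T$, so $x$ is a stable ODE point of $\Phi$. Then $x_j$ is a stable ODE point of $\Phi_j$ for large $j$, a contradiction. Thus $\mathcal O$ is open in $\mathcal X$, and $\mathcal O\cap\mathcal Y$ is open in $\mathcal Y$.

**Part (b).** Let $\mathcal E_R$ be the set of $\Phi\in\mathcal B\setminus\mathcal O$ with $T\le R$ and $\inf_{|x|\ge R}\tau>T$. It is Borel, since both infima can be taken over countable sets. By (19),
$$\mathcal B\setminus\mathcal O=\bigcup_{R\in\mathbb N}\mathcal E_R.$$
Let $K_R=J(2R,0)$, and identify $\mathbb R^N$ with $\mathbb R^N\times\{0\}\subset\mathbb R^3$. For data in $\mathcal E_R$, every first blow-up point $x$ gives a point $(T,x)$ of least time in $K_R\setminus D$. Propositions 9 and 10 therefore give:

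$(\ast)$ If the free wave of $\mathbf h\in\mathcal X$ is positive on $K_R\cap\{t>0\}$, then $\{\lambda:\Phi+\lambda\mathbf h\in\mathcal E_R\}$ is null for every $\Phi\in\mathcal X$.

Taking $\mathbf h=(0,h)$ proves (b).

**Density.** Let $\mathbf h_R=(\chi_R,0)\in\mathcal Y$, where $\chi_R$ is a radial test function equal to $1$ on $\{|x|\le3R\}$. Its free wave equals $1$ on $K_R$.

Let $\Phi\in\mathcal B\cap\mathcal Y$, and take $R\ge T$ as in (19) with $T_1=T$. Let $P=(T,x_0)$, where $x_0$ is a first blow-up point, and consider the data $\Phi+\lambda\mathbf h_R$.

By (16), either $P\notin D_\lambda$ for all $\lambda>0$, or $P\notin D_\lambda$ for all $\lambda<0$. For small $\lambda$ of that sign, the solution blows up by time $T$, so by (19) the datum lies in $\mathcal O\cup\mathcal E_R$. By $(\ast)$ it lies in $\mathcal O$ for almost all such $\lambda$. Letting $\lambda\to0$ completes the proof of (a).

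**Part (c).** Let $\gamma$ be a Gaussian measure with full support in $\mathcal Y$. Its Cameron–Martin space is dense in $\mathcal Y$, and translations by its elements preserve $\gamma$-null sets [Bo, Chapters 2–3].

Choose $\mathbf h$ in that space so close to $\mathbf h_R$ that its free wave is positive on $K_R$. By $(\ast)$ and Fubini's theorem,
$$\int_{\mathbb R}\gamma\big((\mathcal E_R\cap\mathcal Y)-\lambda\mathbf h\big)\,d\lambda=0.$$
So some translate is null, and hence $\gamma(\mathcal E_R\cap\mathcal Y)=0$. Take the union over $R$.

**Part (d).** At a first blow-up point, $\nabla\tau(x_0)=0$. Hence
$$\tau\big(x_0+(T-t)y\big)-t=(T-t)(1+o(1)),$$
locally uniformly in $y$, and (2) gives the second limit.

For the first limit it remains to prove the upper bound. Let $t_j\uparrow T$ and let $x_j$ be arbitrary. By (19) we may assume $x_j\to x$. If $\tau(x)>T$, then $u(t_j,x_j)$ is bounded. Otherwise $x$ is a first blow-up point, and
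$$(T-t_j)^a|u(t_j,x_j)|\le(\tau(x_j)-t_j)^a|u(t_j,x_j)|\to\kappa_0.\qquad∎$$

### Proof of Corollary 2

The open set contains a pair $\Phi$ of test functions, which can be taken radial in the radial case. For such data, our solution is bounded and compactly supported on $[0,T']\times\mathbb R^3$ for every $T'<T$. It therefore coincides there with the finite-energy Strichartz solution. The latter is not global, so $\Phi\in\mathcal B$.

Apply Theorem 1(a) with $\mathcal Y=C_c^\infty\times C_c^\infty$ or its radial subspace. It shows that the open set contains test data in $\mathcal O$. For these data, Theorem 1(d) with $a=\frac12$ gives, for every $R$,
$$\liminf_{t\uparrow T}\int|u(t,x)|^6dx\ge\kappa_0^6\cdot\tfrac43\pi R^3.$$
So $\|u(t)\|_{L^6}\to\infty$, and Sobolev's inequality gives $\|\nabla u(t)\|_{L^2}\to\infty$. ∎
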